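\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[letterpaper,textwidth=5.9in,textheight=8.6in,centering]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\vac}{\mathbf{1}}
\newcommand{\defn}{\textbf}
\newcommand{\qbinom}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}_{\!q}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
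\DeclareMathOperator{\hgt}{ht}

\title[Andrews--Gordon identities for twisted root systems]{Andrews--Gordon identities for twisted affine root systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every standard module of an affine Lie algebra determines an infinite
product of Rogers--Ramanujan type, and one would like a matching sum
side. The identities attached to the curves $x^a=y^b$ provide such sums
in type $A$. We provide them for the vacuum modules of the twisted
algebras $A_{2n-1}^{(2)}$, $D_{n+1}^{(2)}$, $E_6^{(2)}$ and $D_4^{(3)}$,
in every rank and at every level prime to the order of the twist. The
sums have no signs, and their quadratic forms are read off from the
Dynkin diagram. The identities are specializations of a multivariable
identity for a ratio of two characters. We prove it by degenerating an
exceptional $W$-algebra to the current algebra of a derived parabolic
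subalgebra.
\end{abstract}

\maketitle

\section{Introduction}

For $k\geq 1$, the Andrews--Gordon identities \cite{Andrews} include
\begin{equation}\label{eq:AG}
\sum_{N_1\geq\dots\geq N_k\geq 0}
\frac{q^{N_1^2+\dots+N_k^2+N_1+\dots+N_k}}
{(q)_{N_1-N_2}\cdots(q)_{N_{k-1}-N_k}(q)_{N_k}}
=\frac{(q,q^{2k+2},q^{2k+3};q^{2k+3})_\infty}{(q)_\infty}.
\end{equation}
The case $k=1$ is the second Rogers--Ramanujan identity. The product in
\eqref{eq:AG} is the principally specialized character of the level
$2k+1$ vacuum module of $A_1^{(1)}$, divided by that of the level one
module \cite{LW}. The same recipe gives a modular product for any affine
Lie algebra, but it gives no sum.

In type $A$, the missing sums have come from geometry. Huang, Jiang and
Oblomkov \cite{HJO} attached a series $Z_{a,b}(q)$ to the singularity
$x^a=y^b$ and conjectured that it is a product of type $A_{a-1}^{(1)}$
and level $b$. Building on the $A_2$ identities of \cite{ASW,Warnaar},
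Huang, Lau, Ono and Paule \cite{HLOP} proved four cases, and Lau and Ono
\cite{LO} treated $a=3$. The full conjecture is now a theorem of Huang,
Lau and Ono \cite{HLO}.

For other classical types there are sum sides built from Hall--Littlewood
polynomials \cite{BW,GOW,RW}. Less has been published on the exceptional
types. The best known examples are the modulo $9$ identities of Kanade
and Russell \cite{KR}, which belong to $D_4^{(3)}$ at level $3$ and were
proved only recently (see the references in \cite{Wang}). There are also
partition identities at level one \cite{Han}.

\subsection{Which structure produces the identities beyond type $A$?}

The authors of \cite{HLOP} single out the problem of finding structures
that generate such identities in families. We show that one such
structure is a degeneration of $W$-algebras. It handles four families of
twisted affine algebras at once, two of them exceptional.

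Let $\fg$ be a simple Lie algebra of type $B_n$, $C_n$, $F_4$ or $G_2$.
Write $n$ for its rank, $h$ for its Coxeter number, $R_+$ for its
positive roots, and $\alpha_1,\dots,\alpha_n$ for its simple roots in
Bourbaki's numbering. Let $u=3$ for $G_2$ and $u=2$ otherwise. Put
$t_i=1$ if $\alpha_i$ is long and $t_i=u$ if it is short. The following
table gives the twisted affine algebra $\tilde\fg$ with underlying finite
algebra $\fg$, a set $J$ of nodes, and integers $m,s_1,\dots,s_n$.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c|c|c|l}
\fg&\tilde\fg&h&J&m&(s_1,\dots,s_n)\\ \hline
B_n&D_{n+1}^{(2)}&2n&\{i\text{ even}\}&n+1&
s_i=(-1)^{i-1}(n-i)\ (i<n),\ \ s_n=\lceil n/2\rceil\\
C_n&A_{2n-1}^{(2)}&2n&\{1\}&2n-1&(1,\dots,1)\\
F_4&E_6^{(2)}&12&\{1\}&9&(-2,1,2,1)\\
G_2&D_4^{(3)}&6&\{2\}&4&(2,-1)
\end{array}
\]
Let $I$ be the complement of $J$ in $\{1,\dots,n\}$.

Fix a level $b\geq 1$ prime to $u$, and let $k=\lfloor b/u\rfloor$. Set
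$k_i=t_ik$, with two exceptions:
\[
k_n=2k+1\ \text{ for $B_n$ with $n$ odd},\qquad
k_1=3k+1\ \text{ for $G_2$ with $b=3k+2$}.
\]
In these two cases we call the node concerned \defn{special}. The
summation variables are integers $\bN=(N^{(i)}_j)$ subject to
\begin{equation}\label{eq:range}
N^{(i)}_1\geq\dots\geq N^{(i)}_{k_i}\geq N^{(i)}_{k_i+1}:=
\begin{cases}0,&i\in J,\\ -\infty,&i\in I.\end{cases}
\end{equation}
Define the quadratic form
\begin{equation}\label{eq:Q}
Q(\bN):=\sum_{i=1}^n\sum_{j=1}^{k_i}\bigl(N^{(i)}_j\bigr)^2
-\sum_{i\sim i'}\ \sum_{j=1}^{t_{i'}k}
N^{(i)}_{\lceil jt_i/t_{i'}\rceil}N^{(i')}_j,
\end{equation}
where each edge $i\sim i'$ of the Dynkin diagram is taken once, with
$t_i\leq t_{i'}$. The sum side is
\begin{equation}\label{eq:F}
F_b(x_1,\dots,x_n;q):=\sum_{\bN}q^{Q(\bN)}
\prod_{i=1}^n\prod_{j=1}^{k_i}
\frac{x_i^{N^{(i)}_j}}{(q)_{N^{(i)}_j-N^{(i)}_{j+1}}}.
\end{equation}
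Thus a node in $J$ carries an Andrews--Gordon sum. A node in $I$ with
$k_i>0$ carries a bilateral sum and a factor $1/(q)_\infty$.

With $\vartheta_{j;p}:=(q^j,q^{p-j};q^p)_\infty$, the product side is
\[
P_{\fg,b}(q):=\frac{(q^{b+h};q^{b+h})_\infty^n}{(q)_\infty^n}
\prod_{\alpha\in R_+}\vartheta_{\hgt\alpha;\,b+h}.
\]

\begin{theorem}\label{thm:main}
For every $\fg$ in the table and every $b\geq1$ prime to $u$,
\[
F_b(q^{s_1},\dots,q^{s_n};q^m)=E(q)\,P_{\fg,b}(q).
\]
Here $E(q)=(-q^{m/2};q^{m/2})_\infty$ for $B_n$ with $n$ odd, and
$E(q)=1$ in all other cases.
\end{theorem}

For $\fg=A_1$, with $u=2$, $J=\{1\}$ and $m=s_1=1$, the same formula
would read \eqref{eq:AG}. For $D_4^{(3)}$ and $b\geq2$ it says that
\begin{multline*}
\sum_{\substack{N_1\geq\dots\geq N_{b-1}\\ M_1\geq\dots\geq M_k\geq0}}
\frac{q^{\sum_j(4N_j^2+2N_j)+\sum_jM_j(4M_j-1-4N_{3j-2}-4N_{3j-1}-4N_{3j})}}
{(q^4;q^4)_\infty\prod_{j=1}^{b-2}(q^4;q^4)_{N_j-N_{j+1}}
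\prod_{j=1}^{k}(q^4;q^4)_{M_j-M_{j+1}}}\\
=\frac{(q^p;q^p)^2_\infty}{(q)_\infty^2}\,
\vartheta_{1;p}^2\,\vartheta_{2;p}\,\vartheta_{3;p}\,
\vartheta_{4;p}\,\vartheta_{5;p},
\end{multline*}
where $p=b+6$ and $M_{k+1}=0$. When $b=5$ the right side counts
partitions into parts $\not\equiv0,\pm1\pmod{11}$. For $E_6^{(2)}$ at
level $3$, Theorem~\ref{thm:main} gives a six-fold sum for partitions
into parts $\equiv\pm2,\pm3,\pm6,\pm7\pmod{15}$.

Theorem~\ref{thm:main} comes from an identity with free parameters. For
$\gamma=\sum c_i\alpha_i$ write $x^\gamma=\prod x_i^{c_i}$. The level $b$
vacuum module $L(b\Lambda_0)$ of $\tilde\fg$ has the character
\[
\chi_b(x;q):=\sum_{\gamma,r}\dim L(b\Lambda_0)_{b\Lambda_0+\gamma-r\delta}
\;x^\gamma q^r .
\]
For $B_n$, let
$\Theta=\{\epsilon_{2j-1}+\epsilon_{2j}:1\leq j\leq n/2\}$. In the other
types, let $\Theta$ consist of the highest root.

\begin{theorem}\label{thm:char}
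If $x^\theta=q$ for all $\theta\in\Theta$, then
\[
F_b(x;q)\,\chi_1(x;q)=F_1(x;q)\,\chi_b(x;q).
\]
Here $F_1=\sum_{N\in\Z}x_n^Nq^{N^2}/(q)_\infty$ for $B_n$ with $n$ odd,
and $F_1=1$ in all other cases.
\end{theorem}

Behind this identity is a vertex algebra. Let $h^\vee$ be the dual
Coxeter number of $\fg$, and let $L_\kappa(\fg)$ be the simple affine
vertex algebra of level $\kappa=-h^\vee+(b+h)/u$. We write $\cW_b$ for
its Drinfeld--Sokolov reduction at the nilpotent element
$f=\sum_{\theta\in\Theta}e_\theta$.

\begin{theorem}\label{thm:W}
In the variables of Section~\ref{sec:notation}, we have
$\ch\cW_b=F_b(x;q)$.
\end{theorem}

\begin{remark}
The $G_2$ sum is a bilateral relative of the first series evaluated in
\cite{HLOP},
\[
Z_{3,4}(q)=\sum_{n_1,n_2,n_5}
\frac{q^{n_1^2+n_2^2+n_5^2+n_1n_2-n_1n_5}}{(q)_{n_5}}
\qbinom{n_5}{n_1}\qbinom{n_5}{n_2}.
\]
Expand the last factor as
$\sum_lq^{l(n_5-n_1-n_2+l)}\qbinom{n_1}{l}\qbinom{n_5-n_1}{n_2-l}$, and
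put $M=n_1-l$ and $(N_1,N_2,N_3)=(-l,-n_2,M-n_5)$. This gives
\[
Z_{3,4}(q)=\sum_{M\geq0\geq N_1\geq N_2\geq N_3}
\frac{q^{N_1^2+N_2^2+N_3^2+M^2-M(N_1+N_2+N_3)}}
{(q)_M(q)_{-N_1}(q)_{N_1-N_2}(q)_{N_2-N_3}}.
\]
Dropping the condition $N_1\leq0$ and replacing $(q)_{-N_1}$ by
$(q)_\infty$ turns this into $F_4(1,1;q)$ for $G_2$.
\end{remark}

\begin{remark}
Apart from the extra variable at a special node, the form \eqref{eq:Q} is
that of Kuniba, Nakanishi and Suzuki \cite{KNS}. With every node
bilateral it gives vacuum characters of untwisted algebras \cite{BKP}.
With no node bilateral it gives characters of principal subspaces
\cite{FS,Georgiev,BK}. Section~\ref{sec:sum} uses the methods of those
papers. When $\Theta$ is a single root, the algebra $A$ below is an
analogue of Kawasetsu's intermediate vertex subalgebras \cite{Kawasetsu}.
Mapping a $W$-algebra into an integrable module is the Urod construction
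of Bershtein, Feigin and Litvinov \cite{BFL}, who related it to the
Feigin--Stoyanovsky bases for $\fsl_2$. Its general form is due to
Arakawa, Creutzig and Feigin \cite{ACF}; see also \cite{CGGK}.
\end{remark}

\begin{remark}
We do not treat levels divisible by $u$, other highest weights, or
untwisted algebras. We also do not know a point count on a singularity
that gives \eqref{eq:F}.
\end{remark}

\section{Notation and preliminaries}\label{sec:notation}

\subsection*{$q$-Pochhammer symbols}
For $0\leq N\leq\infty$ we write $(a;q)_N=\prod_{0\leq j<N}(1-aq^j)$ and
$(q)_N=(q;q)_N$. A symbol with several first arguments denotes the
product of the individual symbols. Inequalities between series are
coefficientwise.

\subsection*{Gradings}
Let $\fh$ be the Cartan subalgebra of $\fg$, let $e_i,f_i$ be Chevalley
generators, and let $e_\gamma$ denote a root vector. Long roots have
square length $2$. The roots in $\Theta$ are long and mutually
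orthogonal, and $\alpha_i$ is orthogonal to all of them exactly when
$i\in I$. Put
\[
\eta=\tfrac12\sum_{\theta\in\Theta}\theta^\vee,\qquad
\fh^\natural=\bigcap_{\theta\in\Theta}\ker\theta
=\bigoplus_{i\in I}\C\alpha_i^\vee .
\]
We parametrize the solutions of $x^\theta=q$ $(\theta\in\Theta)$ by
\begin{equation}\label{eq:param}
x^\gamma=q^{\gamma(\eta)}z^\gamma,
\end{equation}
where the monomial $z^\gamma$ depends only on $\gamma|_{\fh^\natural}$.
In every character below, $q$ records conformal weight and $z$ records
$\fh^\natural$-weight. The mode $e_\gamma(-r)=e_\gamma\otimes t^{-r}$ is
given the weight $q^rx^\gamma$.

\subsection*{Two subalgebras}
Let $\fn$ be generated by all the $e_i$, and let $\fl$ be generated by
the $e_i,f_i$ with $i\in I$. Put
\[
\fs=\fl+\fn=\fl\ltimes\fu,
\]
where $\fu$ is the nilradical of the parabolic subalgebra defined by $I$.
Let $\fc$ be the centralizer of $f$. It decomposes under $\ad\eta$ as
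$\fc_0\oplus\fc_{1/2}\oplus\fc_1$, and $\fl\subseteq\fc_0$.

\begin{lemma}\label{lem:degenerate}
There is $\xi\in\fh$ with $\alpha_i(\xi)=0$ for $i\in I$ and
$\alpha_i(\xi)=1$ for $i\in J$. The top components of the elements of
$\fc$, for the grading by $\ad\xi$, span $\fs$.
\end{lemma}

\begin{proof}
The conditions determine $\xi$. If $\Theta$ consists of the highest root,
then $\fc=\fs$. For $B_n$, put $\nu=\lfloor n/2\rfloor$. All elements of
positive $\eta$-degree lie in both $\fc$ and $\fs$. The degree zero part
of $\fg$ is $\mathfrak{gl}_{2\nu}\oplus\mathfrak{so}_{2n+1-4\nu}$, and
\[
\fc_0=\mathfrak{sp}_{2\nu}\oplus\mathfrak{so}_{2n+1-4\nu},
\]
where the symplectic form pairs the coordinates $2j-1$ and $2j$. Write
matrices in $2\times2$ blocks. An element of $\mathfrak{sp}_{2\nu}$ has
arbitrary traceless diagonal blocks and arbitrary blocks above the
diagonal, and these determine the rest. So the top components span the
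block upper triangular matrices with traceless diagonal blocks. This is
$\fs\cap\mathfrak{gl}_{2\nu}$. The factor $\mathfrak{so}_{2n+1-4\nu}$
lies in $\fl$.
\end{proof}

\section{The sum side as a character}\label{sec:sum}

An \defn{$\fs$-algebra} is a vertex algebra, graded as above, that is
generated by currents $v(w)=\sum_rv(r)w^{-r-1}$, $v\in\fs$. We require
the relations of the current algebra $\hat\fs$, with central terms only
on $\fl$, normalized by
\[
[e_i(r),f_i(-r)]=\alpha_i^\vee(0)+rk_i\qquad(i\in I).
\]

Here is an example. If there is a special node, it spans a simple factor
$\fsl_2$ of $\fl$, and we let $L'=L_1(\fsl_2)$. Otherwise let $L'=\C$.
The algebra $\hat\fs$ acts diagonally on $L'\otimes L_k(\fg)$, through
that factor on $L'$. Define
\[
A:=U(\hat\fs)\vac\subseteq L'\otimes L_k(\fg).
\]
By integrability, $A$ satisfies
\begin{equation}\label{eq:relations}
e_i(-1)^{k_i+1}\vac=0\qquad(1\leq i\leq n).
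\end{equation}

\begin{prop}\label{prop:sum}
If an $\fs$-algebra $M$ satisfies \eqref{eq:relations}, then
$\ch M\leq F_b$. Moreover, $\ch A=F_b$.
\end{prop}

We first treat the principal subspace $M^+=U(\hat\fn)\vac$. Let $F_b^+$
be the sum \eqref{eq:F} with $N^{(i)}_{k_i+1}=0$ at every node.

\begin{lemma}\label{lem:principal}
If $M$ satisfies \eqref{eq:relations}, then $\ch M^+\leq F_b^+$.
Moreover, $\ch A^+=F_b^+$.
\end{lemma}

\begin{proof}
A quasi-particle of color $i$ and charge $j$ is a coefficient of
$e_i(w)^j$. By \cite[Theorem~3.1]{BK}, the space
$U(t^{-1}\fn[t^{-1}])$ has a basis of monomials in quasi-particles. The
basis monomials having exactly $N^{(i)}_j$ quasi-particles of color $i$
and charge at least $j$, for all $i$ and $j$, are counted by the summand
of \eqref{eq:F}, with all nodes unilateral and $k$ large. In $M$ we have
$e_i(w)^{k_i+1}=0$, so only monomials with $N^{(i)}_{k_i+1}=0$ survive.
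This proves the upper bound.

For the lower bound we use a lattice. Realize $\fg$ by folding $D_{n+1}$,
$A_{2n-1}$, $E_6$ or $D_4$ respectively, so that $e_i$ is a sum of $t_i$
commuting Chevalley generators. Let $\Gamma$ be the sum of $k$ copies of
the unfolded root lattice, together with one copy of the $A_1$ lattice if
there is a special node. The simple roots of $\Gamma$ can be labeled
$\beta_{ij}$, $1\leq j\leq k_i$, in such a way that
\begin{equation}\label{eq:lattice}
Q(\bN)=\tfrac12\Bigl|\sum N^{(i)}_j\beta_{ij}\Bigr|^2 .
\end{equation}
In particular $Q$ is positive definite. The algebra $L'\otimes L_k(\fg)$
embeds in the lattice vertex algebra $V_\Gamma$, with
$e_i(w)=\sum_jY(e^{\beta_{ij}},w)$ up to signs.

Fix $d_1,\dots,d_n\geq0$, and take $d_i$ variables $w_{ir}$ of color $i$.
To a homogeneous linear functional $\lambda$ on $V_\Gamma$ attach the
polynomial
\[
G_\lambda=\prod_{i\sim i'}\prod_{r,r'}(w_{ir}-w_{i'r'})\cdot
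\lambda\Bigl(\prod_{i,r}e_i(w_{ir})\vac\Bigr).
\]
It depends only on the restriction of $\lambda$ to $A^+$. So it suffices
to produce enough linearly independent polynomials $G_\lambda$.

Let $\bN$ be a tuple of partitions, where $N^{(i)}$ has size $d_i$ and at
most $k_i$ parts. Say that $\lambda$ has type $\bN$ if it is supported on
the Fock space of charge $\sum N^{(i)}_j\beta_{ij}$. The product formula
for vertex operators then writes $G_\lambda$ as a sum over all ways of
dividing the variables of color $i$ into sets $X_{ij}$ of size
$N^{(i)}_j$. Up to a common sign, each term is
\begin{equation}\label{eq:term}
g\cdot\prod_{i,j}\ \prod_{\{w,w'\}\subseteq X_{ij}}(w-w')^2
\cdot\prod_{\substack{i\sim i'\\(\beta_{ij},\beta_{i'j'})=0}}\
\prod_{\substack{w\in X_{ij}\\ w'\in X_{i'j'}}}(w-w').
\end{equation}
Here $g$ is a polynomial in the power sums $p_r(X_{ij})$. It can be
prescribed arbitrarily, because the $\beta_{ij}$ are linearly
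independent. The functional $\lambda$ has degree $Q(\bN)+\deg g$ in the
standard grading of $V_\Gamma$.

Let $\pi_\bN$ be the specialization that replaces the variables of color
$i$ by $y_{i1},y_{i2},\dots$, with $y_{ir}$ repeated
$\#\{j:N^{(i)}_j\geq r\}$ times. A term \eqref{eq:term} of type $\bN'$
survives $\pi_\bN$ only if no $X_{ij}$ contains a repeated variable. In
that case any $c$ of the sets of color $i$ contain at most
$N^{(i)}_1+\dots+N^{(i)}_c$ variables in total. Hence $\bN'\leq\bN$ in
the dominance order, in every color. If $\bN'=\bN$, equality for all $c$
forces
\[
X_{ij}=\{y_{ir}:r\leq N^{(i)}_j\}.
\]
All surviving terms are then equal, and $\pi_\bN(G_\lambda)$ is a fixed
nonzero polynomial times the specialization of $g$.

The difference $p_r(X_{ij})-p_r(X_{i,j+1})$ specializes to a power sum in
a block of $N^{(i)}_j-N^{(i)}_{j+1}$ variables, and these blocks are
disjoint. So the specializations of $g$ span a space with Hilbert series
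$\prod_{i,j}1/(q)_{N^{(i)}_j-N^{(i)}_{j+1}}$. For each $\bN$, choose
polynomials $g$ that specialize to a basis of this space. The resulting
$G_\lambda$ are linearly independent: given a relation, apply $\pi_\bN$
for a minimal $\bN$ occurring in it. Thus $\ch A^+\geq F_b^+$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sum}]
By \eqref{eq:relations} for $i\in I$, the $\hat\fl$-module $M$ is
integrable. Let $\mu=\sum_{i\in I}\mu_i\alpha_i^\vee$ be the sum of the
positive coroots of $\fl$, so that $\mu_i>0$ for $i\in I$. Put $\mu_i=0$
for $i\in J$. A translation in the affine Weyl group of $\fl$ lifts to an
invertible operator $T$ on $M$ with
\[
Te_\gamma(r)T^{-1}=\pm e_\gamma(r+\gamma(\mu))\qquad(e_\gamma\in\fs).
\]

For $c\geq0$, the extremal vector $T^c\vac$ is killed by
$t\fh^\natural[t]$ and by the nonnegative modes of the negative root
vectors of $\fl$. The Demazure module $U(\fl[t])T^c\vac$ therefore equals
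$U((\fl\cap\fn)[t])T^c\vac$. These modules increase with $c$ and exhaust
$U(\hat\fl)\vac$. Since $M=U(\hat\fu)U(\hat\fl)\vac$, the spaces
\[
T^cM^+=U(\hat\fn)T^c\vac
\]
increase with $c$ and exhaust $M$.

Let $\boldsymbol\mu$ be the array with entries $N^{(i)}_j=\mu_i$. The
operator $T$ changes weights by
\[
q^dx^\gamma\longmapsto
q^{d-\gamma(\mu)+Q(\boldsymbol\mu)}x^{\gamma-\sum_i\mu_ik_i\alpha_i}.
\]
For $i\in I$ we have
$(\beta_{i'j'},\sum_j\beta_{ij})=\alpha_{i'}(\alpha_i^\vee)$; this uses
the fact that the neighbor of a special node lies in $J$. By
\eqref{eq:lattice}, the change of weights is therefore the substitution
$\bN\mapsto\bN-\boldsymbol\mu$ in the numerator of \eqref{eq:F}.

Lemma~\ref{lem:principal} now bounds $\ch T^cM^+$ by the sum
\eqref{eq:F} with $N^{(i)}_{k_i+1}=-c\mu_i$, with equality for $M=A$. As
$c\to\infty$, these sums increase to $F_b$.
\end{proof}

\section{The algebras $\cW_b$}

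Let $H$ be Drinfeld--Sokolov reduction at $f$, for the Dynkin grading.
With our signs this grading is given by $-\eta$. The functor $H$ is the
cohomology of a complex $C(\,\cdot\,)$, obtained by tensoring with
charged ghosts and with neutral fields $\Phi$ of conformal weight $1/2$.
Put $p=b+h$ and $\kappa=-h^\vee+p/u$. Since $u$ divides $h$, this is an
admissible level with denominator $u$. We use four known facts.

\begin{enumerate}
\item[(W1)] On modules that are locally finite over $\fg[t]$, the
cohomology vanishes outside degree $0$, so $H$ is exact
(\cite{Arakawa}; see \cite[Theorem~3.1]{ACF}). In particular $\cW_b$ is a
quotient of the universal $W$-algebra.

\item[(W2)] The universal $W$-algebra is freely generated by cocycles
$J^{\{v\}}$, $v\in\fc_d$, of conformal weight $1+d$. Each is
$J^{(v)}$ plus a normally ordered polynomial in the fields $\Phi$, the
fields $J^{(v')}$ with $v'\in\fg$ of $\eta$-degree in $[0,d)$, and their
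derivatives. Here $J^{(v)}$ is the current $v$ plus a ghost bilinear. For
$v$ of nonnegative $\eta$-degree, the $J^{(v)}$ form a current algebra
that commutes with the $\Phi$. For $v\in\fc_0$, the $J^{\{v\}}$ form a
current algebra for the form
\[
(\kappa+h^\vee)(v|v')-\tfrac12\tr_\fc(\ad v\,\ad v').
\]
See \cite[Theorems~2.1 and~4.1, (1.12) and (2.5)]{KW04}.

\item[(W3)] The associated variety of $L_\kappa(\fg)$ is the closure of
the orbit of $f$, and $\cW_b$ is nonzero and $C_2$-cofinite
\cite{Arakawa}. The orbit is minimal for $C_n$, $F_4$ and $G_2$. For
$B_n$ it has $2\lfloor n/2\rfloor$ Jordan blocks of size $2$, the others
being of size $1$.

\item[(W4)] Suppose a weight $\lambda$ of level $\kappa$ is regular
dominant, meaning that $\lambda+\hat\rho$ is positive on its positive
integral real coroots. Then $\ch L(\lambda)$ is the alternating sum of
Verma characters over the integral Weyl group \cite[Theorem~1]{KW88}. The
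Euler--Poincar\'e character of the reduction is the numerator of this
formula, under \eqref{eq:param}, divided by a product that depends only
on $\fg$ and $f$ \cite[Theorem~3.1]{KRW}.
\end{enumerate}

\begin{lemma}\label{lem:bosonic}
For $b,b'$ prime to $u$, we have
$\ch\cW_b\cdot\chi_{b'}=\ch\cW_{b'}\cdot\chi_b$.
\end{lemma}

\begin{proof}
The integral real roots of $\kappa\Lambda_0$ are $\alpha+r\delta$ for
$\alpha$ short and $\alpha+ur\delta$ for $\alpha$ long. These are the
real roots of $\tilde\fg$. Their simple roots are $\alpha_1,\dots,\alpha_n$
and $\alpha_0=\delta-\theta_s$, where $\theta_s$ is the highest short
root. The weight $\kappa\Lambda_0+\hat\rho$ takes the value $1$ on
$\alpha_1^\vee,\dots,\alpha_n^\vee$, and the value $p-(h-1)=b+1$ on
$\alpha_0^\vee$. So the normalized numerator in (W4) is the Weyl--Kac
numerator of $\chi_b$. By (W1) and (W4), the ratio $\ch\cW_b/\chi_b$ does
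not depend on $b$.
\end{proof}

\begin{lemma}\label{lem:integrable}
For $i\in I$, the currents $J^{\{e_i\}},J^{\{f_i\}}$ generate an affine
$\fsl_2$ of level $k_i$, and
$\bigl(J^{\{e_i\}}_{(-1)}\bigr)^{k_i+1}\vac=0$ in $\cW_b$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:degenerate}, $\fc$ and $\fs$ have the same
$\fh^\natural$-weights. On $\fh^\natural$, the trace form of $\fc$ is
therefore the average of those of $\fg$ and $\fl$. By (W2), the level is
\[
t_i\Bigl(\frac pu-\frac{h^\vee}2\Bigr)-\frac18\tr_\fl(\ad\alpha_i^\vee)^2 .
\]
For $B_n,C_n,F_4,G_2$ we have $h^\vee=2n-1,\,n+1,\,9,\,4$, and the
subtracted term is $1,\,nt_i/2,\,2t_i,\,1$. The levels are
\[
t_i\frac{b+1}2-1,\qquad t_i\frac{b-1}2,\qquad t_i\frac{b-1}2,\qquad b-1,
\]
which is $k_i$ in each case.

A $C_2$-cofinite vertex algebra is spanned by vectors
$a^1_{(-r_1)}\cdots a^l_{(-r_l)}\vac$, with $r_1>\dots>r_l\geq1$ and with
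the $a^j$ in a fixed finite set \cite{GN}. So the $\fh^\natural$-weights
of $\cW_b$ in conformal weight $D$ have size $O(\sqrt D)$. The vector
$\bigl(J^{\{e_i\}}_{(-1)}\bigr)^D\vac$ has conformal weight $D$ and
weight $D\alpha_i$, so it vanishes for large $D$. Thus $\vac$ generates a
finite-dimensional module of lowest weight $-k_i$ for the $\fsl_2$
generated by $J^{\{e_i\}}_{(-1)}$ and $J^{\{f_i\}}_{(1)}$. The relation
follows.
\end{proof}

\begin{lemma}\label{lem:embedding}
The diagonal action of $\hat\fg$ gives an embedding
$L_\kappa(\fg)\hookrightarrow L_{\kappa-k}(\fg)\otimes L_k(\fg)$.
\end{lemma}

\begin{proof}
The level $\kappa-k$ corresponds to $b_0:=b-uk\in\{1,2\}$. Let $\tilde W$
be the Weyl group of $\tilde\fg$. It is the integral Weyl group of every
weight of the tensor product. The numerator of $\ch L_{\kappa-k}(\fg)$ is
anti-invariant under $\tilde W$, and $\ch L_k(\fg)$ is invariant. Their
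product is therefore a combination of alternating sums attached to
regular dominant weights. By (W4), every composition factor of the tensor
product has a regular dominant highest weight.

The composition factors of the submodule generated by $\vac$ have highest
weights in the dot orbit of $\kappa\Lambda_0$ under $\tilde W$ \cite{KK}.
The only regular dominant weight in this orbit is $\kappa\Lambda_0$. So
the submodule is simple.
\end{proof}

\section{Proof of Theorem~\ref{thm:W}}

\subsection{The upper bound}
Filter $\cW_b$ by giving $J^{\{v\}}$ degree $d$ for $v\in\fc_d$. A
monomial of degree $D$, with $l$ factors and $j$ derivatives, has
conformal weight $D+l+j$. For $v\in\fc_d$, $v'\in\fc_{d'}$ and $r\geq0$,
the vector $J^{\{v\}}_{(r)}J^{\{v'\}}$ has conformal weight $d+d'+1-r$.
Its terms therefore have degree less than $d+d'$, with two exceptions.
For $r=0$ there is a linear term, which is $J^{\{[v,v']\}}$ by (W2). For
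$r=1$ and $d=d'=0$ there is a central term. So the associated graded is a
vertex algebra generated by currents of $\fc$.

Filter once more, giving the current $v\in\fc$ the top $\xi$-degree of
$v$. By Lemmas~\ref{lem:degenerate} and~\ref{lem:integrable}, the new
associated graded is an $\fs$-algebra $M$ that satisfies
\eqref{eq:relations} for $i\in I$. It has the same character as $\cW_b$.

\begin{lemma}\label{lem:relations}
The algebra $M$ also satisfies \eqref{eq:relations} for $i\in J$.
\end{lemma}

\begin{proof}[Proof for $B_n$, $C_n$ and $F_4$]
Put $\beta=\alpha_i$. There is a long root $\alpha$ of $\fl$ with
$(\alpha,\beta)=-1$, namely $\alpha_{i-1}$, $2\epsilon_2$ or $\alpha_2$
respectively. The Weyl group of $\fl$ acts on $M$, so
$e_\alpha(-1)^{k+1}\vac=0$. Applying $\exp(se_\beta(0))$ gives
\begin{equation}\label{eq:conic}
(E_0+sE_1+s^2E_2)^{k+1}\vac=0\qquad(s\in\C).
\end{equation}
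Here $E_j$ is a nonzero multiple of $e_{\alpha+j\beta}(-1)$, except that
$E_2=0$ if $\beta$ is long. The $E_j$ commute.

If $\beta$ is long, then \eqref{eq:conic} gives $E_1^{k+1}\vac=0$.
Suppose $\beta$ is short. We claim that the ideal of $\C[E_0,E_1,E_2]$
generated by the powers in \eqref{eq:conic} contains every form of degree
$2k+1$. Regard the $E_j$ as partial derivatives. A ternary form of degree
$2k+1$ killed by all these powers has multiplicity at least $k+1$ at each
point $(1:s:s^2)$. It is then divisible by the $(k+1)$st power of the
equation of this conic, so it is zero. This proves the claim, and hence
$E_1^{2k+1}\vac=0$.

In both cases $E_1^{k_i+1}\vac=0$. The reflection in $\alpha$ takes
$\alpha+\beta$ to $\beta$, which gives \eqref{eq:relations}.
\end{proof}

For $G_2$ the algebra $\fl$ has no long root, and we find the relation
from the character instead.

\begin{proof}[Proof for $G_2$]
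Let $\gamma=3\alpha_1+\alpha_2$, and substitute $x_1=y^2/q$ and
$x_2=q^2/y^3$. Every negative mode of $\fs$ then has a positive power of
$q$ in its weight, except for $e_1(-1)$ and $e_\gamma(-1)$. These have
weights $y^2$ and $y^3$. So $\ch\cW_b=\ch M$ becomes a power series in
$q$, whose constant term $B_b(y)$ is the Hilbert series of
$\C[e_1(-1),e_\gamma(-1)]\vac$. In particular
\begin{equation}\label{eq:free}
B_b(y)\leq\frac1{(1-y^2)(1-y^3)}.
\end{equation}

Under the Weyl group of $\fg$, this substitution is conjugate to
$e^{-\alpha_0}=e^{-\alpha_1}=y$, $e^{-\alpha_2}=q/y^3$. The nodes $0$ and
$1$ of $D_4^{(3)}$ span an $\fsl_3$. So the constant term of $\chi_b$ is
the principally specialized character of $\mathrm{Sym}^b\C^3$, which is
\[
\frac{(1-y^{b+1})(1-y^{b+2})}{(1-y)(1-y^2)}.
\]
By Lemma~\ref{lem:bosonic}, $B_b(y)=B(y)(1-y^{b+1})(1-y^{b+2})$ for a
series $B(y)=1+\cdots$ independent of $b$. Letting $b\to\infty$ shows
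that $B(y)$ also satisfies \eqref{eq:free}. Hence \eqref{eq:free} is
strict at $y^{b+1}$.

The vectors $e_1(-1)^le_\gamma(-1)^j\vac$ with $2l+3j=b+1$ are therefore
linearly dependent. They have distinct $\eta$-degrees, and $M$ is graded
by $\eta$-degree. So one of them is zero. Fix this pair $(l,j)$, and put
$w_r=e_\gamma(-1)^r\vac$. We claim that $w_{k+1}=0$.

If $w_j=0$ this is clear, since $j\leq k+1$. Otherwise $l\geq1$. The
vector $w_j$ is killed by $f_1(1)$, so it is a lowest weight vector of
weight $3j-(b-1)=2-2l$ for the $\fsl_2$ generated by $e_1(-1)$ and
$f_1(1)$. The vanishing of $e_1(-1)^lw_j$ forces $l>2l-2$. Thus $l=1$ and
$j=k$. Now apply $e_{\gamma-\alpha_1}(0)$ to $e_1(-1)w_k=0$. This
operator kills $w_k$, and its bracket with $e_1(-1)$ is a nonzero
multiple of $e_\gamma(-1)$. So $w_{k+1}=0$.

Finally, the reflection in $\alpha_1$ takes $\gamma$ to $\alpha_2$, which
gives $e_2(-1)^{k+1}\vac=0$.
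\end{proof}

By Proposition~\ref{prop:sum}, we conclude that
$\ch\cW_b=\ch M\leq F_b$.

\subsection{The lower bound}
Put $L=L_k(\fg)$. By Lemma~\ref{lem:embedding}, $\cW_b$ maps to the
cohomology of
\[
C\bigl(L_{\kappa-k}(\fg)\otimes L\bigr)=C\bigl(L_{\kappa-k}(\fg)\bigr)\otimes L .
\]
Grade this complex by the action of $\eta$ on the factor $L$. The
differential is $\mathsf d=\mathsf d_0+\mathsf d_1$, where $\mathsf d_0$
is the differential of the first factor and $\mathsf d_1$ strictly lowers
the degree. By (W1), the cohomology of $\mathsf d_0$ is
$\cW_{b_0}\otimes L$, concentrated in cohomological degree $0$.

Suppose $c=\mathsf dc'$ has cohomological degree $0$, and has no
component of $\eta$-degree above $D$. If $c'$ has such a component, then
its top component is $\mathsf d_0$-closed, hence $\mathsf d_0$-exact. We
can remove it by subtracting a $\mathsf d$-boundary from $c'$. After
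finitely many steps $c'$ has no component above $D$. Therefore the degree
$D$ component of $c$ is $\mathsf d_0$-exact.

The diagonal map sends $J^{(v)}$ to $J^{(v)}\otimes1+1\otimes v$. By (W2)
and a count of conformal weights, the image of $J^{\{v\}}$, $v\in\fc_d$,
has no component of degree above $d$. Its degree $d$ component is
\[
\bar v=\begin{cases}
J^{\{v\}}\otimes1+1\otimes v,&d=0,\\
1\otimes v,&d>0.
\end{cases}
\]
Suppose some monomials in the modes of the $\bar v$ give linearly
independent vectors of $\cW_{b_0}\otimes L$. By the previous paragraph,
the same monomials in the $J^{\{v\}}$ give linearly independent vectors
of $\cW_b$.

The Lie algebra $\fc_0$ is semisimple, and each of its simple factors
contains some $e_i$ with $i\in I$. Apply Lemma~\ref{lem:integrable} to
$b_0$. It shows that the factor of a special node generates $L_1(\fsl_2)$
in $\cW_{b_0}$, and that the currents of all other factors vanish there.
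So the fields $\bar v$ give the diagonal action of $\hat\fc$ on
$L'\otimes L$, and
\[
\ch\cW_b\geq\ch U(\hat\fc)\vac .
\]

Now grade $L'\otimes L$ by the action of $\xi$ on $L$. By
Lemma~\ref{lem:degenerate}, every nonzero monomial vector of $A$ is the
top component of a vector of $U(\hat\fc)\vac$ of the same weight. Hence
$\ch U(\hat\fc)\vac\geq\ch A$, and $\ch A=F_b$ by
Proposition~\ref{prop:sum}. Together with the upper bound, this proves
Theorem~\ref{thm:W}. \qed

\section{Theorem~\ref{thm:W} implies Theorems~\ref{thm:char} and~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:char}]
Take $b'=1$ in Lemma~\ref{lem:bosonic} and apply Theorem~\ref{thm:W}. For
$b=1$ we have $k=0$, so \eqref{eq:F} has no summation variable unless
there is a special node. This gives the stated value of $F_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\rho^\vee\in\fh$ take the value $1$ on every simple root, and let
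$\sigma_i$ be the simple reflections. Then $s_i=\alpha_i(\sigma\rho^\vee)$
for an element $\sigma$ of the Weyl group. For $C_n$, $F_4$ and $G_2$,
take $\sigma=1$, $\sigma_1\sigma_2$ and $\sigma_2$. For $B_n$, take the
permutation that sends $\rho^\vee=(n,n-1,\dots,1)$ to $(n,1,n-1,2,\dots)$.
In each case
\[
\theta(\sigma\rho^\vee)=m=1+\hgt\theta_s\qquad(\theta\in\Theta).
\]

By the first equality, we may substitute
$(x;q)\mapsto(q^{s_1},\dots,q^{s_n};q^m)$ in Theorem~\ref{thm:char}. This
is well defined on series, because in each of them the exponent of $q$
grows quadratically with the exponents of $x$. By the second equality and
Weyl invariance, $\chi_b$ becomes its principal specialization.

The dual of $\tilde\fg$ is the untwisted affinization of the dual of
$\fg$, and a root system has the same multiset of heights as its dual.
Lepowsky's product formula \cite[\S10.10]{Kac} therefore evaluates the
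principal specialization as $\Pi_{b+h}/\Pi_h$, where
\[
\Pi_p:=(q^p;q^p)_\infty^n\prod_{\alpha\in R_+}\vartheta_{\hgt\alpha;\,p}.
\]
The number $a_j$ of positive roots of height $j$ is the number of
exponents of $\fg$ that are at least $j$. The exponents are symmetric
about $h/2$, so $a_j+a_{h+1-j}=n$ for $1\leq j\leq h$. Hence
$\Pi_{h+1}=(q)_\infty^n$, and $\chi_b/\chi_1$ specializes to
$\Pi_{b+h}/\Pi_{h+1}=P_{\fg,b}(q)$.

It remains to specialize $F_1$. For $B_n$ with $n$ odd we have $s_n=m/2$,
and the Jacobi triple product gives
\[
\frac1{(q^m;q^m)_\infty}\sum_{N\in\Z}q^{mN^2+mN/2}=(-q^{m/2};q^{m/2})_\infty .
\]
In all other cases $F_1=1$. So $F_1$ specializes to $E(q)$, as required.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Andrews} G. E. Andrews, \emph{An analytic generalization of the Rogers--Ramanujan identities for odd moduli}, Proc. Nat. Acad. Sci. USA \textbf{71} (1974), 4082--4085.

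\bibitem{ASW} G. E. Andrews, A. Schilling and S. O. Warnaar, \emph{An $A_2$ Bailey lemma and Rogers--Ramanujan-type identities}, J. Amer. Math. Soc. \textbf{12} (1999), 677--702.

\bibitem{Arakawa} T. Arakawa, \emph{Associated varieties of modules over Kac--Moody algebras and $C_2$-cofiniteness of $W$-algebras}, Int. Math. Res. Not. (2015), 11605--11666.

\bibitem{ACF} T. Arakawa, T. Creutzig and B. Feigin, \emph{Urod algebras and translation of $W$-algebras}, Forum Math. Sigma \textbf{10} (2022); arXiv:2010.02427.

\bibitem{BW} N. Bartlett and S. O. Warnaar, \emph{Hall--Littlewood polynomials and characters of affine Lie algebras}, Adv. Math. \textbf{285} (2015), 1066--1105.

\bibitem{BFL} M. Bershtein, B. Feigin and A. Litvinov, \emph{Coupling of two conformal field theories and Nakajima--Yoshioka blow-up equations}, Lett. Math. Phys. \textbf{106} (2016), 29--56.

\bibitem{BK} M. Butorac and S. Ko\v{z}i\'c, \emph{Principal subspaces for the affine Lie algebras in types $D$, $E$ and $F$}, J. Algebraic Combin. \textbf{56} (2022); arXiv:1902.10794. Theorem~3.1 covers all types; types $B$, $C$ and $G$ are proved in the earlier papers of Butorac cited there.

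\bibitem{BKP} M. Butorac, S. Ko\v{z}i\'c and M. Primc, \emph{Parafermionic bases of standard modules for affine Lie algebras}, Math. Z. \textbf{298} (2021), 1003--1032.

\bibitem{CGGK} T. Creutzig, N. Garner, B. Go and H. Kim, \emph{$W$-algebras of the Deligne--Cvitanovi\'c exceptional series and the minimal 3d $\mathcal N=4$ SCFT}, arXiv:2603.17394.

\bibitem{FS} B. Feigin and A. Stoyanovsky, \emph{Quasi-particles models for the representations of Lie algebras and geometry of flag manifold}, arXiv:hep-th/9308079.

\bibitem{GN} M. R. Gaberdiel and A. Neitzke, \emph{Rationality, quasirationality and finite $W$-algebras}, Comm. Math. Phys. \textbf{238} (2003), 305--331.

\bibitem{Georgiev} G. Georgiev, \emph{Combinatorial constructions of modules for infinite-dimensional Lie algebras, I}, J. Pure Appl. Algebra \textbf{112} (1996), 247--286.

\bibitem{GOW} M. J. Griffin, K. Ono and S. O. Warnaar, \emph{A framework of Rogers--Ramanujan identities and their arithmetic properties}, Duke Math. J. \textbf{165} (2016), 1475--1527.

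\bibitem{Han} S. Han, \emph{Rogers--Ramanujan type identities at $\Lambda_0$ from perfect crystals of exceptional quantum affine algebras}, arXiv:2512.06480.

\bibitem{HJO} Y. Huang, R. Jiang and A. Oblomkov, \emph{Quot scheme of points on torus knot singularities}, arXiv:2608.16086.

\bibitem{HLO} Y. Huang, K. Lau and K. Ono, \emph{Rogers--Ramanujan identities from the geometry of $X^a=Y^b$}, arXiv:2609.20567.

\bibitem{HLOP} Y. Huang, K. Lau, K. Ono and P. Paule, \emph{Algebraic geometric framework of Rogers--Ramanujan identities}, arXiv:2608.15219.

\bibitem{Kac} V. G. Kac, \emph{Infinite dimensional Lie algebras}, 3rd ed., Cambridge University Press, 1990.

\bibitem{KK} V. G. Kac and D. A. Kazhdan, \emph{Structure of representations with highest weight of infinite-dimensional Lie algebras}, Adv. Math. \textbf{34} (1979), 97--108.

\bibitem{KRW} V. G. Kac, S.-S. Roan and M. Wakimoto, \emph{Quantum reduction for affine superalgebras}, Comm. Math. Phys. \textbf{241} (2003), 307--342.

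\bibitem{KW88} V. G. Kac and M. Wakimoto, \emph{Modular invariant representations of infinite-dimensional Lie algebras and superalgebras}, Proc. Nat. Acad. Sci. USA \textbf{85} (1988), 4956--4960.

\bibitem{KW04} V. G. Kac and M. Wakimoto, \emph{Quantum reduction and representation theory of superconformal algebras}, Adv. Math. \textbf{185} (2004), 400--458.

\bibitem{KR} S. Kanade and M. C. Russell, \emph{IdentityFinder and some new identities of Rogers--Ramanujan type}, Exp. Math. \textbf{24} (2015), 419--423.

\bibitem{Kawasetsu} K. Kawasetsu, \emph{The intermediate vertex subalgebras of the lattice vertex operator algebras}, Lett. Math. Phys. \textbf{104} (2014), 157--178.

\bibitem{KNS} A. Kuniba, T. Nakanishi and J. Suzuki, \emph{Characters in conformal field theories from thermodynamic Bethe ansatz}, Modern Phys. Lett. A \textbf{8} (1993), 1649--1659.

\bibitem{LO} K. Lau and K. Ono, \emph{Modularity of point counts for the curves $X^a=Y^b$: new Rogers--Ramanujan identities}, arXiv:2608.05480.

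\bibitem{LW} J. Lepowsky and R. L. Wilson, \emph{A Lie theoretic interpretation and proof of the Rogers--Ramanujan identities}, Adv. Math. \textbf{45} (1982), 21--72.

\bibitem{RW} E. M. Rains and S. O. Warnaar, \emph{Bounded Littlewood identities}, Mem. Amer. Math. Soc. \textbf{270} (2021).

\bibitem{Wang} L. Wang, \emph{Proofs of four Takigiku--Tsuchioka conjectures on level $2$ principal characters of $A^{(2)}_{2\ell-1}$}, arXiv:2610.18666.

\bibitem{Warnaar} S. O. Warnaar, \emph{The $A_2$ Andrews--Gordon identities and cylindric partitions}, Trans. Amer. Math. Soc. Ser. B \textbf{10} (2023), 715--765.

\end{thebibliography}

\end{document}
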